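\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title{The Erd\H{o}s--Falconer distance problem in vector spaces over extension fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q=p^n$ be odd, let $d$ be even and take $E\subset\F_q^d$. We prove that if $\#E\ge q^{d/2+\epsilon}$ and $n\ge3/\epsilon$, then $E$ determines a positive proportion of all distances. This establishes the even-dimensional Erd\H{o}s--Falconer conjecture in every fixed odd characteristic. We also show that $\#E\ge q^{d/2+1/5}$ suffices for all odd $q$. For non-prime fields the previous exponent was $d/2+1/3$. The proofs use auxiliary polynomials in variables twisted by powers of the Frobenius map.
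\end{abstract}

\tableofcontents

\section{Introduction}

Erd\H{o}s asked how few distances a finite subset of Euclidean space can determine. Falconer's continuous version of the question asks whether Hausdorff dimension greater than $d/2$ forces a distance set of positive measure. This paper concerns the finite field problem modelled on these two by Iosevich and Rudnev (\cite{IR07}).

Let $q=p^n$ be a power of an odd prime $p$, and let $Q$ be a non-degenerate quadratic form on $\F_q^d$, for instance $x_1^2+\dots+x_d^2$. The distance set of $E\subset\F_q^d$ is
$$\Delta(E)=\{Q(x-y):x,y\in E\}.$$
We write $X\lesssim Y$, or $Y\gtrsim X$, if $X\le cY$ with an absolute constant $c$. A subscript indicates dependence on a parameter.

Using Kloosterman sums, Iosevich and Rudnev proved that
\begin{equation}\label{IR}
\#\Delta(E)\gtrsim\min\left\{q,\frac{\#E}{q^{(d-1)/2}}\right\}
\end{equation}
once $\#E$ exceeds a large multiple of $q^{d/2}$. Thus $q^{(d+1)/2}$ points give a positive proportion of the distances. In odd dimensions this exponent is sharp (\cite{HIKR11}). In even dimensions their conjecture is now stated as follows.

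\begin{conjecture}\label{conj}
If $d$ is even, $\epsilon>0$ and $\#E\ge q^{\frac d2+\epsilon}$, then $\#\Delta(E)\gtrsim_\epsilon q$.
\end{conjecture}

For prime $q$ this was recently settled by Pham, Shen, Tran and Xue (\cite{PSTX26}). The incidence theorems behind their work are limited by the characteristic, and they fail for configurations defined over subfields. For general $q$ the best known exponent is $\frac d2+\frac13$ (\cite{Z26}, \cite{PSX26}).

\subsection{Statement of results}

In the statements below $d\ge2$ is even, $K_0$ is a large absolute constant, and $E\subset\F_q^d$ has cardinality $Kq^{d/2}$.

\begin{theorem}\label{main}
(i) If $K\ge K_0$, then
$$\#\Delta(E)\gtrsim\frac{q}{pn}.$$
(ii) If $K\ge K_0\,p(p+n)$, then
$$\#\Delta(E)\gtrsim q\min\left\{1,\frac{\log K}{\log q}\right\}.$$
\end{theorem}

If $n\ge3/\epsilon$, then $q^\epsilon\ge K_0p(p+n)$ for all but finitely many $q$, and we obtain the following.

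\begin{corollary}\label{fixedchar}
Conjecture \ref{conj} holds for all fields of degree $n\ge3/\epsilon$. In particular, it holds in every fixed odd characteristic.
\end{corollary}

The next result is uniform in the characteristic.

\begin{theorem}\label{uniform}
If $K\ge K_0$, then $\#\Delta(E)\gtrsim\min\{q,\ K^{5/3}q^{2/3}\}$.
\end{theorem}

\begin{corollary}
For every odd $q$, if $\#E\ge q^{\frac d2+\frac15}$, then $\#\Delta(E)\gtrsim q$.
\end{corollary}

\begin{remark}
For $K=K_0$ the estimate (\ref{IR}) gives $q^{1/2}$ distances. Theorem \ref{uniform} gives $q^{2/3}$, and for fixed $p$ Theorem \ref{main} gives $q/\log q$. An unbounded loss at this endpoint is unavoidable; see Section \ref{examples}. We do not prove Conjecture \ref{conj} when $n\ge2$ is fixed and $p\to\infty$.
\end{remark}

\subsection{Related work}

The planar exponent $\frac43$ comes from \cite{CEHIK12} and \cite{BHIPR17}. It was carried to all even dimensions by Zhang (\cite{Z26}) and by Pham, Shen and Xue (\cite{PSX26}), whose reduction to the plane we use. Over prime fields the planar exponent $\frac54$ was obtained in \cite{MPPRS22}, and the solution in \cite{PSTX26} followed Lewko's Szemer\'edi--Trotter theorem (\cite{L26}). Murphy and Petridis (\cite{MP19}) found planar sets of size $q^{4/3}$ which miss a positive proportion of the distances, so our conclusions cannot be upgraded to almost all distances.

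Several of our tools are borrowed. The passage from equal distances to intersecting lines is that of Elekes and Sharir (\cite{ES11}) and Guth and Katz (\cite{GK15}). Auxiliary surfaces and their components are used as in \cite{GK15} and \cite{K15}, and separate degree bounds in two groups of variables appear in \cite{L26} and \cite{PSTX26}. Lowering degrees by means of the Frobenius map goes back to Stepanov (\cite{S69}). Lemma \ref{CB} is a Cayley--Bacharach argument in the spirit of \cite{EP90}, and Lemma \ref{det} is a form of the determinant method of \cite{BP89}.

\section{Graphs on matrices and applications to distance sets}

Let $M$ be the space of $2\times2$ matrices over $\F_q$, and let $k$ be an algebraic closure of $\F_q$.

\begin{definition}
Let $m\ge1$. An \emph{$m$-graph} is a graph $\Gamma$ on a set $Z\subset M$ such that $\det(z-w)=0$ for every edge $zw$, and each vertex $z$ has at most $m$ neighbors on any affine line through $z$. The number of edges is denoted by $e(\Gamma)$.
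\end{definition}

The distance theorems follow from two estimates for such graphs.

\begin{theorem}\label{graph1}
Let $\Gamma$ be a $1$-graph on $Z$.

(i) If $\#Z\le q^2$, then $e(\Gamma)\lesssim pnq^3$.

(ii) If $\#Z\le\kappa q^2$, where $\kappa$ is an integer with $c_0p(p+n)\le\kappa\le q$ and $c_0$ is a large absolute constant, then $e(\Gamma)\lesssim\kappa^2q^3\log q/\log\kappa$.
\end{theorem}

\begin{theorem}\label{graph2}
Every $m$-graph on $Z$ satisfies
$$e(\Gamma)\lesssim\#Z\left(\frac{\#Z}{q}+qm+q^{4/3}m^{1/3}\right).$$
\end{theorem}

\subsection{Deduction of Theorems \ref{main} and \ref{uniform}}

By \cite[Theorem 1.1]{PSX26}, for any $E\subset\F_q^d$ with $d$ even there are a non-degenerate binary form and a set $E'\subset\F_q^2$ such that
$$\#E'\gtrsim\min\{\#E/q^{d/2-1},\,q^2\}$$
and the distance set of $E'$ for that form lies in $\Delta(E)$. So it is enough to treat $d=2$. (If $K>q$, the planar case of Theorem \ref{uniform} already gives $\gtrsim q$ distances. Bounded $q$ is trivial throughout.)

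Let $d=2$ and $N=\#E=Kq$, with $16\le K\le q$. If $N_\ell$ is the number of points of $E$ on the line $\ell$, then $\sum N_\ell=(q+1)N$ and $\sum N_\ell^2=N^2+qN$. Hence $\sum(N_\ell-K)^2\le qN$, and
$$\sum_{N_\ell>2K}N_\ell^2\le4qN\le N^2/4.$$
Call $(x,y)\in E\times E$ \emph{good} if $x\ne y$ and the line through $x,y$ has at most $2K$ points of $E$. At least $N^2/2$ pairs are good.

We may assume that $Q=ax_1^2+bx_2^2$. The linear isomorphism
$$(x,x')\mapsto\begin{pmatrix}x_1-x_1'&-b(x_2+x_2')\\ x_2-x_2'&a(x_1+x_1')\end{pmatrix}$$
turns $Q(x)-Q(x')$ into the determinant, and identifies $E\times E$ with a set $Z\subset M$. Join $(x,x')$ to $(y,y')$ if $(x,y)$ and $(x',y')$ are good and $Q(x-y)=Q(x'-y')$. Projection to the first factor shows that this is an $m$-graph with $m=2K$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
e(\Gamma)\gtrsim N^4/\#\Delta(E).
\end{equation}
Theorem \ref{graph2} gives $e(\Gamma)\lesssim N^2(N^2/q+qN^{1/3})$, and Theorem \ref{uniform} follows.

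Next let $1\le\kappa\le K/8$ be an integer, and choose $\kappa q^2$ vertices uniformly at random. Keep an edge $zw$ if $z$ and $w$ are chosen and no other neighbor of either on the line $zw$ is chosen. Given that $z$ and $w$ are chosen, the edge is lost with probability at most $2m\kappa/K^2\le\frac12$. By (\ref{CS}), some choice leaves a $1$-graph with $\gtrsim\kappa^2q^4/\#\Delta(E)$ edges. Theorem \ref{graph1}, with $\kappa=1$ and with $\kappa=\lfloor K/8\rfloor$, now gives Theorem \ref{main}.

\subsection{Lines and types}

To $z\in M$ we attach the line
$$\ell_z=\{(t,\ z_{11}+tz_{12},\ z_{21}+tz_{22}):t\in k\}\subset k^3.$$
For $Y\subset M$ and $g\in\F_q^3$ put $Y_g=\{z\in Y:g\in\ell_z\}$. We say that $w-z$, or an edge $zw$, has \emph{type} $(s_0,t_0)\in\F_q^2$ if
\begin{equation}\label{type}
w-z=v\begin{pmatrix}s_0t_0&-s_0\\-t_0&1\end{pmatrix},\qquad v\ne0.
\end{equation}
In this case $\ell_z$ and $\ell_w$ meet at a point with first coordinate $t_0$.

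Up to scalars, only $2q+1$ matrices of rank one have no type. So a $1$-graph has $O(q\,\#Z)$ edges without a type, and in Sections \ref{twist} and \ref{nolog} we discard them. A vertex of a $1$-graph lies on at most one edge of each type.

\section{Two lemmas on interpolation}

Let $\Omega$ be an algebraically closed field. A finite set $Y\subset\Omega^2$ is \emph{$(e,e')$-independent} if every function on $Y$ is the restriction of a polynomial whose degrees in the two variables are at most $e$ and $e'$.

\begin{lemma}\label{CB}
Let $Y$ be a minimal set which is not $(3e,3e')$-independent. Let $G_0,G_1,G_2$ have degrees at most $(e,e')$, and suppose that $G_1,G_2$ have finitely many common zeros. If $G_0G_1$ and $G_0G_2$ vanish on $Y$, then so does $G_0$.
\end{lemma}

\begin{proof}
By minimality, a polynomial of degrees at most $(3e,3e')$ which vanishes at all points of $Y$ but one vanishes on $Y$. Suppose that $Y'=\{y\in Y:G_0(y)\ne0\}$ is not empty. It lies in the finite complete intersection defined by $G_1,G_2$ in $\PP^1\times\PP^1$. The Koszul resolution of its ideal sheaf $\mathcal I$ gives $H^1(\mathcal I(2e,2e'))=0$, so $Y'$ is $(2e,2e')$-independent. Take a polynomial of these degrees which is non-zero at exactly one point of $Y'$. Its product with $G_0$ gives a contradiction.
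\end{proof}

We shall combine this with the following fact. A non-zero finite-dimensional space of polynomials over an infinite field, with greatest common divisor $G_0$, contains elements $G_0G_1$ and $G_0G_2$ with $G_1,G_2$ coprime.

\begin{lemma}\label{det}
Let $F$ be a field. Consider a non-singular square matrix over $F[T]$ with rows indexed by $Y$ and entries of degree at most $e$. Suppose we are given triples $(T_g,Y_g,\sigma_g)$, with $T_g\in F$, $Y_g\subset Y$ and integers $\sigma_g\ge1$, such that sets $Y_g$ with the same $T_g$ are disjoint. Assume that the Taylor coefficients of order less than $\sigma_g$ at $T_g$ of the columns span a subspace of $F^{Y_g}$ of dimension at most $\#Y_g/2$. Then
$$\sum_g\sigma_g\,\#Y_g\le2e\,\#Y.$$
\end{lemma}

\begin{proof}
Row operations over $F$ inside $Y_g$ make at least half of these rows divisible by $(T-T_g)^{\sigma_g}$. The determinant has at most $e\,\#Y$ zeros, counted with multiplicity.
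\end{proof}

Below, $\psi(j)=\binom{j+3}{3}$ for $j\ge0$ and $\psi(j)=0$ for $j<0$.

\section{Frobenius twists and proof of Theorem \ref{graph1}(i)}\label{twist}

\subsection{The auxiliary polynomials}

Fix a factorization $q=PR$ into powers of $p$, where $1$ is allowed. In the polynomial ring $k[s,A,B,T,D]$ put
$$C=A^P+TB^P-s^PD.$$
Let $V(a,b)$ be spanned by the products of a monomial in $s,A,B$ of degree at most $a$ with a monomial in $T,C,D$ of degree at most $b$. For $z\in M$ put
$$A_z=z_{11}+sz_{21},\qquad B_z=z_{12}+sz_{22},\qquad D_z=z_{21}^P+Tz_{22}^P.$$
Under this substitution $C$ becomes $C_z=z_{11}^P+Tz_{12}^P$. We say that $G$ \emph{vanishes on $z$} if it becomes zero in $k[s,T]$. This imposes at most $(a+1)(b+1)$ linear conditions on $V(a,b)$.

Because the entries of $z$ lie in $\F_q$, the substitution satisfies a second relation,
\begin{equation}\label{second}
C^R+sD^R=A+T^RB.
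\end{equation}
Let $\Omega$ be an algebraic closure of $k(s,T)$, and put $u=A+T^{1/P}B$, $u'=C+s^{1/R}D$. Modulo (\ref{second}),
\begin{equation}\label{uu}
u^P=C+s^PD,\qquad u'^R=A+T^RB.
\end{equation}
So $A,B$ are linear in $u,u'^R$, and $C,D$ are linear in $u^P,u'$. These formulas identify the quotient of $\Omega[A,B,D]$ by (\ref{second}) with $\Omega[u,u']$. The matrices $z$ become distinct points of the $(u,u')$-plane, and elements of $V(a,b)$ become polynomials of degrees at most $(a+Pb,\ Ra+b)$.

\begin{lemma}\label{geometry}
(a) Each non-zero $G\in k[s,A,B,T,D]$ has a least pair $(a,b)$ with $G\in V(a,b)$. This \emph{bidegree} is additive under products, and
$$\dim V(a,b)=\psi(a)\psi(b)-\psi(a-P)\psi(b-1).$$
(b) If $G\in V(a,b)$ and $G'\in V(a',b')$ are coprime and $b,b'<R$, then they have finitely many common zeros in the $(u,u')$-plane.
\end{lemma}

We use the Grothendieck--Lefschetz theorem in the following form, which holds in every characteristic (\cite[Chapter IV, Theorems 1.5 and 3.1]{H70}). Let $X$ be a smooth projective variety of dimension at least $4$, and let $\Sigma\subset X$ be a very ample divisor with $H^i(\Sigma,\OO_\Sigma(-j\Sigma))=0$ for $i=1,2$ and all $j\ge1$. Then $\operatorname{Pic}X\to\operatorname{Pic}\Sigma$ is an isomorphism.

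\begin{proof}
Put $\omega(x,y)=x_2y_0+x_3y_1-x_0y_2-x_1y_3$. With powers taken coordinatewise, define in $\PP^3\times\PP^3$
$$X=\{\omega(x^P,y)=0\},\qquad\Sigma=X\cap\{\omega(x,y^R)=0\}.$$
The $y$-gradient of the first equation and the $x$-gradient of the second never vanish. One of the other two partial gradients vanishes identically, since $p$ divides $P$ or $R$. Hence $X$ and $\Sigma$ are smooth, of dimensions $5$ and $4$. In the chart $x=(1,s,A,B)$, $y=(1,T,C,D)$, the variety $X$ is affine space with coordinates $s,A,B,T,D$, and $\Sigma$ is given by (\ref{second}). The complement of the chart in $X$ consists of the prime divisors $x_0=0$ and $y_0=0$, which therefore generate $\operatorname{Pic}X$.

A line bundle $\OO(a,b)$ on $\PP^3\times\PP^3$ has cohomology only in degrees $0,3,6$, and only in degree $6$ if $a,b<0$. The restriction sequences give the following facts.
\begin{itemize}
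\item Every section of $\OO(a,b)$ on $X$ or $\Sigma$ comes from a bihomogeneous form. In particular $\Sigma$ is connected, and there are no non-zero sections if $a<0$ or $b<0$.
\item Restriction of sections from $X$ to $\Sigma$ is bijective if $b<R$.
\item $H^1(\Sigma,\OO(a,b))=H^2(\Sigma,\OO(a,b))=0$ if $a,b<0$.
\end{itemize}
Thus $V(a,b)=H^0(X,\OO(a,b))$. Part (a) follows, the bidegree being the pair of pole orders along the two boundary divisors.

By the Grothendieck--Lefschetz theorem, every prime divisor of $\Sigma$ is cut out by a bihomogeneous form $H$. Suppose that $G$ and $G'$ vanish on such a divisor and that it meets the chart. Then $G=HG_1$ and $G'=HG_1'$ on $\Sigma$, for some forms $G_1,G_1'$. Since $b,b'<R$, these identities hold on $X$, contradicting coprimality. So the common zero set of $G,G'$ in the affine part of $\Sigma$ has dimension at most $2$. Its fibre over the generic point of the $(s,T)$-plane is finite, which is (b).
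\end{proof}

\subsection{Expansion at a matrix}

Given $z\in M$ and a non-zero $G\in V(a,b)$, write $\delta A=A-A_z$, and so on, and expand
$$G=\sum g_{hij}(s,T)\,(\delta A)^h(\delta B)^i(\delta D)^j.$$
Since $\delta C=(\delta A)^P+T(\delta B)^P-s^P\delta D$, we have
\begin{equation}\label{degs}
\deg_sg_{hij}\le a+jP,\qquad\deg_Tg_{hij}\le b.
\end{equation}
Let $\nu_z(G)$ be the least value of $h+i+j$ with $g_{hij}\ne0$. Let $j_z(G)$ be the least $j$ with $g_{00j}\ne0$, or $\infty$ if there is none.

Let $G,G'$ be as in Lemma \ref{geometry}(b). Their intersection number at $z$ in the $(u,u')$-plane is at least $\nu_z(G)\nu_z(G')$. It is also at least $\min\{j_z(G),j_z(G'),R\}$, because modulo $\delta A,\delta B$ the relation (\ref{second}) reads $(s-s^q)(\delta D)^R=0$. B\'ezout's theorem on $\PP^1\times\PP^1$ gives
\begin{multline}\label{bezout}
\sum_{z\in M}\max\bigl\{\nu_z(G)\nu_z(G'),\ \min\{j_z(G),j_z(G'),R\}\bigr\}\\
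\le(a+Pb)(Ra'+b')+(a'+Pb')(Ra+b).
\end{multline}

Derivatives in $s,A,B$ preserve $V(a,b)$. Hasse derivatives of order $r$ in $T$ or $D$ map it into $V(a+rP,b-r)$. If $G$ is squarefree and non-constant, a generic linear combination $G'$ of its five first derivatives is coprime to $G$, since $k$ is perfect. Moreover $\nu_z(G')\ge\nu_z(G)-1$. So (\ref{bezout}) implies that
\begin{equation}\label{mult}
\sum_{z\in M}\nu_z(G)(\nu_z(G)-1)\lesssim qR(a+P)\qquad(G\text{ squarefree},\ a\le q,\ b<R).
\end{equation}

The reason for introducing these polynomials is that they confine the types of the edges at $z$ to a curve.

\begin{lemma}\label{curve}
Let $G\in V(a,b)$ be non-zero, with $b<R$, and put $\nu=\nu_z(G)$. There is a non-zero $f\in k[s,T]$ with
$$\deg_sf\le a+\nu P,\qquad\deg_Tf<(\nu+1)R,$$
such that $f(s_0,t_0^P)=0$ whenever $G$ vanishes on some $w$ with $w-z$ of type $(s_0,t_0)$. If $j=j_z(G)$ is finite, $g_{00j}$ has the same vanishing property. If $G\in k[s,A,B,T^r,D^r]$, where $r\le R$ is a power of $p$, then both polynomials lie in $k[s,T^r]$.
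\end{lemma}

\begin{proof}
Put $\eta=s-s_0$ and $\theta=T-t_0^P$. By (\ref{type}), on $w$ we have $\delta A=-t_0v\eta$, $\delta B=v\eta$ and $\delta D=v^P\theta$. Hence
\begin{equation}\label{onw}
\sum g_{hij}(s,T)(-t_0)^hv^{h+i+Pj}\eta^{h+i}\theta^j=0.
\end{equation}
Choose $l$ so that $g_{hil}\ne0$ for some $h+i=\nu-l$, and put
$$f=\sum_{h+i=\nu-l}g_{hil}(s,T)(-T^R)^h.$$
By (\ref{degs}) and $b<R$, this is non-zero and has the stated degrees. Since $(t_0^P)^R=t_0$, the coefficient of $\eta^{\nu-l}\theta^l$ in (\ref{onw}) is a non-zero multiple of $f(s_0,t_0^P)$. Similarly, for $j=j_z(G)$ the coefficient of $\eta^0\theta^j$ is $v^{Pj}g_{00j}(s_0,t_0^P)$. The last assertion follows from $D^r=D_z^r+(\delta D)^r$.
\end{proof}

\subsection{Summation over the powers of $p$}

Theorem \ref{graph1}(i) is the case $Y=Z$ of the next statement.

\begin{proposition}\label{crude}
Let $\Gamma$ be a $1$-graph on $Z$, and let $Y\subset Z$ with $\#Y\lesssim q^2$. The number of edges with an endpoint in $Y$ is $\lesssim pnq(\#Z+q^2)$.
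\end{proposition}

\begin{proof}
Splitting $Y$ into boundedly many parts, we may assume that $\#Y<q^2/36$. For $0\le l\le n$ take $P=p^l$. Since $\dim V(P-1,R-1)\ge q^3/36>q\,\#Y$, some non-zero $G_l$ in this space vanishes on $Y$. By Lemma \ref{geometry}(a) we may take it squarefree. Put $\rho_l(z)=\nu_z(G_l)+1$. By (\ref{mult}),
$$\sum_{z\in Z}\rho_l(z)^2\lesssim\#Z+q^2.$$

Fix $z\in Z$. Let $N(t)\le q$ count the edges from $z$ to $Y$ whose type has second coordinate $t$. If $N(t)>\rho_lp^l$, the polynomial of Lemma \ref{curve} vanishes identically at $T=t^{p^l}$. This happens for at most $\rho_lq/p^l$ values of $t$. Sorting $t$ by the least $l$ with $N(t)\le\rho_lp^l$, we get
$$\sum_tN(t)\le\rho_0q+pq\sum_{l=1}^n\rho_l\rho_{l-1}.$$
Sum over $z$ and apply Cauchy--Schwarz.
\end{proof}

\section{Removal of the logarithm and proof of Theorem \ref{graph1}(ii)}\label{nolog}

The last proof treats each power of $p$ separately. Vanishing to higher order will let us treat a long range at once.

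A \emph{flag} is a pair $(z,g)$ with $z\in Z_g$. An edge $zw$ lies on the two flags $(z,g)$ and $(w,g)$, where $g=\ell_z\cap\ell_w$. The \emph{degree} of a flag is the number of edges of $\Gamma$ on it, which is at most $q$. The \emph{level} of an edge is the larger of the degrees of its flags. Degrees and levels always refer to the original graph.

\begin{proposition}\label{window}
Let $\Gamma$ be a $1$-graph on at most $\kappa q^2$ vertices, where $\kappa\ge pn$ is an integer, and let $PR=q$. One can delete $O(\kappa^2q^3)$ edges so that every flag retains at most $c_1\kappa P$ edges of level at most $\kappa^{3/2}P$. Here $c_1\ge400$ is absolute.
\end{proposition}

Assume this for the moment. Let $P_1$ be the largest power of $p$ not exceeding $\kappa^{1/2}/(4c_1)$. If $c_0$ is large, then $P_1\ge p$ and $\log P_1\gtrsim\log\kappa$. Apply the proposition for each $P=P_1^l\le q$, $l\ge0$. Delete also the $O(\kappa^2q^3)$ edges of level at most $4c_1\kappa$. In all, $O(\kappa^2q^3\log q/\log\kappa)$ edges are deleted.

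Charge each remaining edge to a flag whose degree is its level. That degree lies in $(4c_1\kappa P,\,4c_1\kappa PP_1]$ for one of our values of $P$, so the flag is charged at most a quarter of its degree. The degrees add up to $2e(\Gamma)$, so at most half of the edges remain. This proves Theorem \ref{graph1}(ii).

We turn to the proof of the proposition. Put
$$W=\kappa^{1/2},\qquad\Lambda=\min\{q,\ W\kappa P\},\qquad\alpha_0=400\kappa P.$$
There is nothing to prove unless $\alpha_0<\Lambda$. We assume this, so that $400\kappa<R$.

\subsection{Decomposition of the vertex set}

Let $\alpha\ge\alpha_0$ be an integer. Call $Y\subset Z$ \emph{$\alpha$-free} if it is $(3(\alpha+q),\,3R(\alpha+1))$-independent in the $(u,u')$-plane. Call an irreducible polynomial of bidegree $(a,b)$ \emph{$\alpha$-crowded} for $Y$ if it vanishes on at least $q(aR+b\alpha)/300$ elements of $Y$.

\begin{lemma}\label{dichotomy}
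If $Y$ is not $\alpha$-free, some irreducible polynomial is $\alpha$-crowded for $Y$.
\end{lemma}

\begin{proof}
We may take $Y$ minimal. With $\phi(a)=\psi(a)-\psi(a-P)$, we have
$$\dim V(a,b)=\phi(a)\psi(b)+\psi(a-P)\bigl(\psi(b)-\psi(b-1)\bigr).$$
The second term is non-decreasing in $a$ and $b$, and so are $\phi(a)/(a+1)$ and $\psi(b)/(b+1)$. Also $\phi(\alpha)\psi(R-1)\ge qR^2\alpha^2/36$.

The elements of $V(\alpha,R-1)$ vanishing on $Y$ form a subspace of codimension at most $2\alpha R\,\#Y<qR^2\alpha^2/36$, so it is non-zero. Let $G_0$ be their greatest common divisor, of bidegree $(a,b)$. By Lemmas \ref{CB} and \ref{geometry}(b), $G_0$ vanishes on $Y$. The subspace lies in $G_0\cdot V(\alpha-a,R-1-b)$, so
$$2\alpha R\,\#Y\ge\frac{qR^2\alpha^2}{36}\max\left\{\frac a{\alpha+1},\frac bR\right\}.$$
Thus $\#Y\ge q(aR+b\alpha)/288$. Since bidegrees add, one of the irreducible factors of $G_0$ is $\alpha$-crowded.
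\end{proof}

Consider the numbers $2^l\alpha_0<2\Lambda$, $l\ge0$. At step $i\ge1$, let $\alpha_i$ be the largest of them for which the remaining vertex set has an $\alpha_i$-crowded polynomial $H_i$. Let $(a_i,b_i)$ be its bidegree, and remove the set $Z_i$ of remaining vertices on which it vanishes. When the process stops, call the remainder $Z_0$.

By the lemma, $Z_0$ is $\alpha_0$-free, and $Z_i$ is $2\alpha_i$-free if $\alpha_i<\Lambda$. Since $\sum\#Z_i\le\kappa q^2$,
\begin{equation}\label{budget}
\sum_{i\ge1}a_i\le300\kappa P,\qquad\sum_{i\ge1}\alpha_ib_i\le300\kappa q,\qquad\sum_{i\ge1}b_i<R.
\end{equation}
The product $H=\prod H_i$ is squarefree. Let $r_i$ be the largest power of $p$, possibly $1$ or $\infty$, such that $H_i\in k[s,A,B,T^{r_i},D^{r_i}]$. Put $I=\{i\ge1:r_i<W\}$.

\subsection{Exceptional vertices}

For $w\in Z$ write $\nu_w=\nu_w(H)$, $j_{w,i}=j_w(H_i)$ and
$$x_w=\sum_{i\in I}\min\{(j_{w,i}-r_i)_+,\,R\}.$$
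For $i\in I$, one of the Hasse derivatives of $H_i$ of order $r_i$, in $T$ or in $D$, is non-zero. Call it $H_i'$. It lies in $V(a_i+r_iP,\,b_i-r_i)$, so it is coprime to $H_i$, and $j_w(H_i')\ge j_{w,i}-r_i$. For this pair the right side of (\ref{bezout}) is $\lesssim\kappa q(a_i+Pb_i)+q(Ra_i+b_i)$. Using (\ref{budget}) and (\ref{mult}), we find that
\begin{equation}\label{averages}
\sum_{w\in Z}x_w\lesssim\kappa q^2,\qquad\sum_{w\in Z}\nu_w^2\lesssim\kappa q^2.
\end{equation}

Call $w$ \emph{regular} if $\nu_w\le W$ and $x_w<\kappa$. Only $O(q^2)$ vertices are not regular. By Proposition \ref{crude} they lie on $O(pn\kappa q^3)=O(\kappa^2q^3)$ edges, and we delete these. We have $j_{w,i}>0$ for at most $\nu_w$ indices $i$. Since $\kappa<R$, a regular vertex therefore satisfies
\begin{equation}\label{regular}
\sum_{i\in I}j_{w,i}\le2\kappa,\qquad\sum_{i\in I}\frac{j_{w,i}}{r_i}\le\nu_w+x_w.
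\end{equation}

\subsection{Heavy classes}

Let $g=(t_0,\gamma_1,\gamma_2)\in\F_q^3$ and $\theta=T-t_0^P$. On every $z\in M_g$ we have, with $\xi=z_{22}^P$,
\begin{equation}\label{fibre}
A=\gamma_1+s\gamma_2-t_0B,\qquad D=\gamma_2^P+\theta\xi,\qquad C=\gamma_1^P+\theta(B^P-s^P\xi).
\end{equation}
Now regard $B$ and $\xi$ as variables over $k(s)$. The substitution (\ref{fibre}) is consistent with the definition of $C$. It turns an element of $V(a,b)$ into a polynomial in $\theta$ whose coefficient of $\theta^l$ has degrees at most $(a+lP,\,l)$ in $(B,\xi)$.

Let $\mu_i(g)$ be the order in $\theta$ of the image of $H_i$, possibly $\infty$. If it is finite, the lowest coefficient is a non-zero polynomial in $(B,\xi)$ which vanishes on $(Z_i)_g$. Put also $\mu_0(g)=0$, $a_0=\alpha_0$ and $N_i(g)=\#(Z_i)_g$.

Suppose that $i=0$, or that $i\in I$ and $\alpha_i<\Lambda$. Divide the exponents of $u$ and $u'$ by $P$ and $R$ with remainder, and use (\ref{uu}). Freeness and $\alpha_i<q$ then show that the $\Omega$-valued functions on $Z_i$ are spanned by monomials of degree $O(\alpha_i)$ in $A,B$ and $O(R)$ in $C,D$. A basis chosen from these monomials gives a non-singular matrix over $k(s)[T]$ with entries of degree $O(R)$.

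Let $1\le\sigma\le W$. On $(Z_i)_g$, the Taylor coefficients of order less than $\sigma$ of the columns are polynomials in $(B,\xi)$ of degrees at most $(O(\alpha_i),\,\sigma-1)$. For $i\ge1$ we may count them modulo a non-zero polynomial of degrees at most $(a_i+\mu_iP,\,\mu_i)$, provided $\mu_i=\mu_i(g)$ is finite. As $\sigma P\le\alpha_i$, they span in all cases a space of dimension at most
$$c_2(\mu_i(g)\alpha_i+\sigma a_i),$$
with $c_2$ absolute. We call such a class $Z_i$ \emph{heavy at $g$} if
$$N_i(g)>4c_2(\mu_i(g)\alpha_i+a_i).$$
All other classes, including those with $i\ge1$ and either $i\notin I$ or $\alpha_i\ge\Lambda$, are \emph{light at $g$}.

Apply Lemma \ref{det} with $\sigma_g=\lfloor\min\{W,N_i(g)/(4c_2a_i)\}\rfloor$, reading the quotient as $\infty$ if $a_i=0$. It gives
$$\sum_{g:\ Z_i\text{ heavy at }g}N_i(g)\min\{W,\ N_i(g)/a_i\}\lesssim R\,\#Z_i.$$
Let $F(g)$ be the sum of $N_i(g)$ over the classes heavy at $g$. If those with $N_i(g)\ge Wa_i$ carry half of $F(g)$, their terms add up to at least $WF(g)/2$. Otherwise the remaining terms add up to $\gtrsim F(g)^2/(\kappa P)$, by Cauchy--Schwarz and $\sum_{i\ge0}a_i\lesssim\kappa P$. Summing over $g$ and multiplying by $\kappa P$, we conclude that
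\begin{equation}\label{heavy}
\sum_gF(g)\min\{F(g),\Lambda\}\lesssim\kappa^2q^3.
\end{equation}

\subsection{Light classes}

Call a flag $(w,g)$ \emph{admissible} if $w$ is regular and the flag has degree at most $\Lambda$. We claim that the number of edges on such a flag which lead to classes light at $g$ is at most $O(\kappa P)+L(w,g)$, where $L\ge0$ and
\begin{equation}\label{light}
\sum_gL(w,g)\lesssim\kappa q(1+\nu_w+x_w).
\end{equation}

First take together all classes with $i\ge1$, $i\notin I$. Apply Lemma \ref{curve} at $w$ to the product of their polynomials, with $r$ the least power of $p$ which is at least $W$. The resulting $f$ has degree $O(\kappa P)$ in $s$. So these classes receive $O(\kappa P)$ edges from the flag unless $f(s,t_0^P)$ vanishes identically. Since $f\in k[s,T^r]$, that happens for at most $(\nu_w+1)R/W$ values of $t_0$. Each contributes at most $\Lambda\le W\kappa P$ edges, which agrees with (\ref{light}).

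Next let $i\in I$ and $j=j_{w,i}$. Let $f=g_{00j}$ be the corresponding coefficient of $H_i$ at $w$, and let $o(g)$ be its order in $\theta$. By (\ref{degs}), $\sum_go(g)\le b_i$. If $o(g)=0$, Lemma \ref{curve} allows at most $a_i+jP$ edges to $Z_i$. If $o(g)>0$, then $o(g)\ge r_i$, as $f\in k[s,T^{r_i}]$. Setting $B=B_w$ in (\ref{fibre}) gives $\delta A=\delta B=0$ and $\delta D=\theta(\xi-w_{22}^P)$. Hence
$$\mu_i(g)\le j+o(g)\le(1+j/r_i)\,o(g).$$
If $Z_i$ is light at $g$, it therefore receives
$$\lesssim a_i+\alpha_i(1+j/r_i)\,o(g)$$
edges. This also holds if $\alpha_i\ge\Lambda$, by admissibility. By (\ref{budget}) and (\ref{regular}), the terms $a_i+jP$ add up to $O(\kappa P)$, and the other terms satisfy (\ref{light}). Finally, if $Z_0$ is light at $g$, then $N_0(g)\lesssim\kappa P$. This proves the claim.

By (\ref{averages}), the sum of $L(w,g)$ over all admissible flags is $O(\kappa^2q^3)$. So we may delete this many edges and leave each admissible flag with $O(\kappa P)$ edges to light classes.

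At each $g$ with $F(g)\ge\kappa P$, delete also all edges on the admissible flags $(w,g)$ for which $w$ lies in a class heavy at $g$. There are at most $F(g)$ such flags, each of degree $\lesssim\min\{F(g),\Lambda\}+L(w,g)$. By (\ref{heavy}) this costs $O(\kappa^2q^3)$ edges.

Both flags of a surviving edge of level at most $\Lambda$ are admissible. On any flag, $O(\kappa P)$ such edges lead to light classes and fewer than $\kappa P$ lead to heavy ones. This proves Proposition \ref{window}, and with it Theorem \ref{main}.

\section{Lines in three dimensions and proof of Theorem \ref{graph2}}

This section uses only the $q$-th power map, and does not depend on Sections \ref{twist} and \ref{nolog}.

\begin{proposition}\label{special}
Let $\Gamma$ be an $m$-graph on $Z$, and let $h$ be an integer with $h\ge m$ and $hq^2\ge\#Z$. One can mark $O(q\,\#Z/h)$ pairs $(z,g)$, $z\in Z_g$, so that there are $O(qh\,\#Z)$ ordered adjacent pairs $(z,w)$ whose lines meet at a point $g$ with $(z,g)$ unmarked.
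\end{proposition}

To deduce Theorem \ref{graph2}, take $h=\lceil\max\{\#Z/q^2,\,m,\,(qm)^{1/3}\}\rceil$. Apply the proposition to any non-empty induced subgraph and to its transpose. The lines $\ell_z,\ell_w$ meet above $t$ exactly when $(1,t)$ spans the right kernel of $w-z$. We count the one remaining direction $(0,1)$ as marked.

By Markov's inequality, some vertex $z$ has $O(1+q/h)$ marked right kernels, $O(1+q/h)$ marked left kernels, and only $O(qh)$ neighbors $w$ for which a kernel of $w-z$ is unmarked. The two kernels determine $w-z$ up to a scalar. So $z$ has degree
$$\lesssim qh+m(1+q/h)^2\lesssim qh.$$
Removing such vertices one at a time gives $e(\Gamma)\lesssim qh\,\#Z$, as required.

\subsection{Interpolation of lines}

Let $\Omega$ now be an algebraic closure of $k(t)$. Put $y_z=(z_{11}+tz_{12},\,z_{21}+tz_{22})\in\Omega^2$ and $\beta_z=(z_{12},z_{22})$.

\begin{lemma}\label{surface}
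Let $a\ge1$ be an integer and $\#Y<a^2/6$. If the points $y_z$, $z\in Y$, are not $(3a,3a)$-independent, then an irreducible surface of some degree $e$ contains at least $ea/6$ of the lines $\ell_z$.
\end{lemma}

\begin{proof}
Take $Y$ minimal. The polynomials on $k^3$ of degree less than $a$ which vanish on the lines form a space of codimension at most $a\,\#Y<\psi(a-1)$. Coprime polynomials remain coprime over $\Omega$, by Gauss's lemma. So by Lemma \ref{CB} the greatest common divisor of this space vanishes on the lines. If it has degree $e$, then
$$a\,\#Y\ge\psi(a-1)-\psi(a-1-e)\ge ea^2/6.$$
One of its irreducible factors has the required property.
\end{proof}

\begin{lemma}\label{stepanov}
Let $\lambda\ge1$ be an integer and $\#Y\le\lambda q^2$. Suppose that every function on $\{y_z:z\in Y\}$ is given by a polynomial over $\Omega$ of total degree less than $\lambda q$. Then
\begin{equation}\label{step1}
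\sum_g\#Y_g\min\{\lambda,\ \#Y_g/\lambda\}\lesssim q\,\#Y.
\end{equation}
If moreover the lines lie on a surface which has multiplicity $\mu(g)$ at $g$, then
\begin{equation}\label{step2}
\sum_{g:\ \#Y_g\ge6\lambda\mu(g)}\#Y_g\lesssim q\,\#Y/\lambda.
\end{equation}
\end{lemma}

\begin{proof}
Fix a graded monomial order. Let $S$ be the set of exponents $e\in\mathbb Z_{\ge0}^2$ for which $y^e$, as a function on $Y$, is not a combination of earlier monomials. Then $S$ is closed downwards, $\#S=\#Y$, and $|e|<\lambda q$ on $S$. Write $e=i+qj$ with $i\in[0,q)^2$. In each coordinate,
$$y^q-y=(t^q-t)\beta.$$
So $y^i\beta^j$ is a non-zero multiple of $y^e$ plus terms of lower degree, and these functions, for $e\in S$, form a basis. They give a non-singular matrix over $k[t]$ with entries of degree less than $2q$.

The exponents $j$ lie in $J=\{j:qj\in S\}$, which is closed downwards and has $|j|<\lambda$. Each $j\in J$ off the axes accounts for its own $q\times q$ square in $S$. Hence $\#J\le\#Y/q^2+2\lambda\le3\lambda$.

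On $Y_g$, where $g=(t_0,\gamma)$, we have $y=\gamma+(t-t_0)\beta$. So the Taylor coefficients of order less than $\sigma\le\lambda$ are combinations of the monomials $\beta^j$ with $j\in J+[0,\sigma)^2$. There are at most
$$3\lambda+2(\sigma-1)\lambda+(\sigma-1)^2\le4\sigma\lambda$$
of these. Apply Lemma \ref{det} with $\sigma_g=\lfloor\min\{\lambda,\#Y_g/(8\lambda)\}\rfloor$ at the points with $\#Y_g\ge8\lambda$. At the other points use $\sum_g\#Y_g=q\,\#Y$. This proves (\ref{step1}).

For (\ref{step2}), the tangent cone at $g$ places the points $\beta_z$, $z\in Y_g$, on a curve of degree at most $\mu(g)$. For $\sigma=\lambda$ our monomials have degree less than $3\lambda$, so on that curve they span at most $3\lambda\mu(g)$ dimensions. Apply Lemma \ref{det} with $\sigma_g=\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{special}}

At step $i\ge1$ choose an irreducible surface $H_i=0$, of degree $e_i$, which maximizes the number of remaining lines on it divided by its degree. Call this ratio $qh_i$. If $h_i\ge h$, remove the corresponding set $Z_i$ of vertices. Otherwise stop, call the remainder $Z_0$, and put $h_0=h$.

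Lemma \ref{surface} with $a=\lceil7qh_i\rceil$ shows that Lemma \ref{stepanov} applies to every $Z_i$, with $\lambda=\lceil49h_i\rceil$. Write $N_i(g)=\#(Z_i)_g$, and let $\mu_i(g)$ be the multiplicity of $H_i$ at $g$. For $z\in Z_0$, mark $(z,g)$ if $N_0(g)>h^2$. For $z\in Z_i$, $i\ge1$, mark it if $N_i(g)>300h_i\mu_i(g)$. By (\ref{step1}) and (\ref{step2}), $O(q\,\#Z/h)$ pairs are marked.

Consider adjacent $z,w$ whose lines meet at $g$, with $z\in Z_0$ and $(z,g)$ unmarked. Those with $w\in Z_0$ number at most $\sum_{N_0(g)\le h^2}N_0(g)^2\lesssim qh\,\#Z$, by (\ref{step1}). Those with $(w,g)$ marked number $\lesssim h^2\cdot q\,\#Z/h$. It remains to count the edges which are unmarked at an endpoint in some $Z_i$ with $i\ge1$. We count them from the other endpoint $w$.

Write $H_i=\sum_jf_j(t)(y-y_w)^j$, with $j\in\mathbb Z_{\ge0}^2$. Let $\nu=\nu_i(w)$ be the least $|j|$ with $f_j\ne0$, and fix such a coefficient $f$. Let $g\in\ell_w$ have first coordinate $t_0\in\F_q$.

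If $f(t_0)\ne0$, the tangent cone at $g$ consists of at most $\nu$ planes containing $\ell_w$. The matrices whose lines pass through $g$ in one such plane lie on one affine line through $w$. So these points contribute at most $qm\nu$ neighbors in all.

If $f(t_0)=0$, then $\mu_i(g)\le(\nu+1)\operatorname{ord}_{t_0}f$. These points contribute at most $300h_i(\nu+1)e_i=300(\nu+1)\#Z_i/q$ unmarked neighbors in all.

Summing over $i$, we get $O(qh(1+\nu(w)))$ edges, where $\nu(w)=\sum_i\nu_i(w)$ is the multiplicity of $H=\prod H_i$ along $\ell_w$. The polynomial $H$ is squarefree, of degree $e\le\#Z/(qh)$, so $e^2\le\#Z$. A generic directional derivative of $H$ is coprime to $H$. B\'ezout's theorem in $\Omega^2$, applied at the points $y_w$, gives $\sum_w\nu(w)(\nu(w)-1)\le e^2$. Hence $\sum_w\nu(w)\le2\,\#Z$. This proves Proposition \ref{special}, and with it Theorem \ref{uniform}.

\section{Examples at the critical cardinality}\label{examples}

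The hypothesis $K\ge K_0$ cannot be weakened to $K\ge1$. If $q$ is a square and $Q=x_1^2+x_2^2$, then $E=\F_{\sqrt q}^2$ has $q$ points and $\sqrt q$ distances.

Nor does any constant value of $K$ guarantee a positive proportion of the distances. Fix a prime $p\equiv1\pmod4$, as large as we please, so that $x_1^2+x_2^2$ is equivalent to $x_1x_2$. Let $n=2h-1$, write $\F_q=\F_p(\vartheta)$, and put
$$U=\{f(\vartheta):f\in\F_p[t],\ \deg f<h\},\qquad E=U\times U.$$
Then $K=p$ and $\Delta(E)=U\cdot U$. We now follow Erd\H{o}s's multiplication table argument. As $h\to\infty$, almost all polynomials of degree less than $h$ have $(1+o(1))\log h$ irreducible factors, counted with multiplicity. The same is true of polynomials of degree less than $n$. Almost all of our products have twice as many factors, so $\#\Delta(E)=o(q)$. Thus the factor $n$ in Theorem \ref{main}(i) cannot be replaced by a constant.

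The case of Conjecture \ref{conj} which remains open is that of a fixed degree $n\ge2$ and large $p$. There our results give the exponent $\frac d2+\min\{\frac15,\frac2n\}$.

\end{document}
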